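# Optimal Stochastic Homogenization without Ellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantitative stochastic homogenization of divergence-form equations has been developed for coercive coefficients. Coercivity supplies the monotone energies, or the semigroup, with which one passes from one length scale to the next. It fails for composites with a negative permittivity. We show that it can be dropped. Consider any bounded stationary coefficient field with finite range of dependence for which the whole-space problem is well posed. We construct the correctors and prove that their spatial averages converge at the rate of the central limit theorem. We then bound the two-scale expansion error by $\varepsilon$ for $d\ge3$ and by $\varepsilon|\log\varepsilon|^{1/2}$ for $d=2$, with almost Gaussian moments. The result covers complex nonsymmetric systems, and two-phase media at every negative contrast outside the spectrum.

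## 1. Introduction

Stochastic homogenization goes back to Kozlov [19] and Papanicolaou and Varadhan [22]. Its modern quantitative theory was shaped by Gloria and Otto [16] and Armstrong and Smart [4]. For uniformly elliptic coefficients with finite range of dependence, the optimal estimates are due to Armstrong, Kuusi, and Mourrat [2, 3] and to Gloria and Otto [17]. High contrast is treated in [1]. A proof of such estimates has three parts:

- **(A)** Approximate the corrector by a field that depends on the coefficients only within a distance $r$.
- **(B)** Find a scale $r$ at which this approximation is good.
- **(C)** Use independence to improve the error from scale to scale.

Each part relies on positivity. In [2], the local fields minimize convex energies, and (B) follows from the monotonicity of these energies. In [17], they come from the parabolic semigroup. If the coefficient changes sign, there is neither a minimum principle nor a semigroup. Moreover, the Dirichlet problem on a cube can be ill posed even though the whole-space problem is well posed.

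Earlier work has weakened ellipticity in two directions. Gloria, Neukamm, and Otto [14, 15] need coercivity only in integrated form. They assume a functional inequality for the law of the coefficients, and they point out that the finite-range theory uses the pointwise condition. Indefinite coefficients, which describe metal inclusions in a dielectric, have been homogenized in the periodic case by Bunoiu and Ramdani [7] and by Bonnetier, Dapogny, and Triki [6]. For random media, Dang, Gorb, and Jiménez Bolaños [9] show that large indefinite patches can destroy well-posedness. They conclude that a theory of random sign-changing media needs restricted ensembles, such as negative inclusions with a hard-core distance. We know of no optimal error estimates for these ensembles.

The aim of this paper is a theory whose only structural assumption is well-posedness. For (A), we write the equation as the difference of two unitary operators and damp the low frequencies in one of them. The damped problem is automatically stable and exponentially local. For (B), we show that the squared errors at $N$ dyadic scales sum to $o(N)$. That stability alone yields such a *quasi-orthogonality*, and that $o(N)$ can replace a monotone energy, is an idea of Feischl [13] from the analysis of adaptive finite elements. Our version is proved directly, with Hilbert's inequality. For (C), we follow the T-matrix of multiple scattering theory (see [21]) through the scales. It obeys an exact quadratic recursion of Polchinski type [23], as in the flow approach of [10]. The use of a quadratic error to bootstrap exponents comes from [2], and the decomposition into approximately local contributions from [17].

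The paper contributes the following:

- The optimal corrector and error estimates for every well-posed system with bounded finite-range coefficients, with no condition on sign or symmetry.
- The homogenized law in this generality. It is a linear relation. It is the graph of a matrix for real scalar equations, but for systems it can contain a constraint.

## 2. Model Problem & Localization

Let $d\ge2$, $m\ge1$, $\mathbb M:=\mathbb C^{m\times d}$, and $n:=md$. For $f\in L^2:=L^2(\mathbb R^d;\mathbb M)$, we consider

$$-\operatorname{div}\big(a(\cdot/\varepsilon)\nabla u_\varepsilon\big)=\operatorname{div}f\quad\text{in }\mathbb R^d,\qquad \nabla u_\varepsilon\in L^2.\tag{2.1}$$

Let $\Pi$ be the orthogonal projection of $L^2$ onto gradients. Its symbol is $\Pi(\xi)E=(E\xi)\otimes\xi/|\xi|^2$. Fix $\Lambda\ge1$, and let $\Omega$ be the set of measurable fields $a\colon\mathbb R^d\to\mathcal L(\mathbb M)$ such that

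$$|a|\le\Lambda,\qquad \|\nabla u\|_{L^2}\le\Lambda\|\Pi a\nabla u\|_{L^2},\qquad \|\nabla u\|_{L^2}\le\Lambda\|\Pi a^*\nabla u\|_{L^2}\tag{2.2}$$

whenever $\nabla u\in L^2$. These are the inf-sup conditions for (2.1), and they are invariant under dilations. Taking $\nabla u=\Pi E$ gives

$$\|E\|_{L^2}\lesssim\|\Pi aE\|_{L^2}+\|(1-\Pi)E\|_{L^2}\qquad\text{for all }E\in L^2.\tag{2.3}$$

With the $L^1_{\rm loc}$ topology, $\Omega$ is a Polish space. Throughout, $\mathbb P$ is a probability measure on $\Omega$ with two properties:

- **(P1)** It is invariant under translations by $\mathbb Z^d$.
- **(P2)** The restrictions of $a$ to two sets at $\ell^\infty$-distance at least $1$ are independent.

We measure random variables by

$$[X]_\gamma:=\sup_{p\ge1}p^{-\gamma}\|X\|_{L^p(\Omega)}.$$

For $\gamma>0$, the bound $[X]_\gamma\le1$ implies $\mathbb P(|X|>t)\le2\exp(-ct^{1/\gamma})$. The constants $c,C>0$, and those hidden in $\lesssim$, depend only on $d,m,\Lambda$ and on the exponents $\gamma,\theta,\kappa$ that occur in the estimate. The letters $r,R,\rho$ always denote dyadic numbers $1,2,4,\dots$, and $\square_r(x):=x+[0,r)^d$.

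### 2.1. Correctors and the homogenized law

A field $F$ is *stationary* if $F(x+z;a)=F(x;a(\cdot+z))$ for $z\in\mathbb Z^d$. We write

$$\langle F\rangle:=\mathbb E\int_{\square_1(0)}F,\qquad F^\circ:=F-\langle F\rangle.$$

Let $\mathcal H$ be the Hilbert space of stationary fields with $\|F\|_{\mathcal H}^2:=\langle|F|^2\rangle<\infty$. Translations by $\mathbb R^d$ form a strongly continuous unitary group on $\mathcal H$, so bounded Fourier multipliers act on $\mathcal H$ by the spectral theorem. Since (P2) implies ergodicity, the frequency $\xi=0$ corresponds to the deterministic constants.

The *corrector space* and the *homogenized law* are

$$\mathcal C:=\{Z=(E,J)\in\mathcal H:\ J=aE,\ \operatorname{curl}E=0,\ \operatorname{div}J=0\},\qquad \mathcal A:=\{\langle Z\rangle:Z\in\mathcal C\}.$$

The homogenized problem asks for $\nabla\bar u,\bar\jmath\in L^2$ with

$$(\nabla\bar u,\bar\jmath)\in\mathcal A\ \text{ a.e.},\qquad-\operatorname{div}\bar\jmath=\operatorname{div}f.\tag{2.4}$$

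In the elliptic case, $E=e+\nabla\phi_e$ is the usual corrected gradient and $\mathcal A$ is the graph of the homogenized matrix.

### 2.2. Equivalent unitary formulation

The doubled field $\tilde a(E_1,E_2):=(a^*E_2,aE_1)$ is Hermitian. It satisfies (2.2), (P1), and (P2) with $2m$ in place of $m$. This will reduce the main theorem to the Hermitian case, so **the constructions and lemmas of Sections 2–4 assume $a=a^*$.** We set

$$U:=(a-i)(a+i)^{-1},\qquad S:=1-2\Pi.$$

Both operators are unitary, and $S=S^*$. These are the variables of Eyre and Milton [12] with an imaginary reference medium. On $\mathcal H$, let $S_\infty$ be the multiplier that equals $S(\xi)$ for $\xi\ne0$ and vanishes at $\xi=0$.

**Lemma 2.1.** *The operator $U-S$ is invertible on $L^2$, with $\|(U-S)^{-1}\|\lesssim1$. A pair $(E,aE)\in\mathcal H$ belongs to $\mathcal C$ if and only if $(U-S_\infty)(a+i)E$ is constant.*

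*Proof.* For $J=aE$ and $v=J+iE$, we have $Uv=J-iE$. Hence

$$(U-S)v=2\big(\Pi J-i(1-\Pi)E\big).\tag{2.5}$$

The two terms are orthogonal, so (2.3) shows that $U-S$ is bounded below. The same holds for $(U-S)^*=-U^*(U-S)S$. Applying (2.5) to the mean-free parts in $\mathcal H$ proves the second claim. ∎

### 2.3. Damping and locality

For real $t>0$, let $H_t:=e^{t^2\Delta}$, with Gaussian kernel $g_t$. The *damped reflection* is $S_t:=(1-H_{2t})S$. It annihilates constants, and

$$H_{2r}=H_r^4,\qquad S_R-S_r=H_{2r}S_t\quad\text{for }t=\sqrt{R^2-r^2}.\tag{2.6}$$

Let $X=X(a)$ be an operator on $L^2$ that is covariant under integer translations. We call $X$ *$r$-local* if

$$\|1_{\square_r(x)}X(a)1_{\square_r(y)}\|\le Ce^{-c|x-y|/r},\qquad \|1_{\square_r(x)}(X(a)-X(a'))\|\le Ce^{-c\ell/r}$$

for all $x,y$, all $\ell\ge0$, and all $a,a'\in\Omega$ that agree within distance $\ell$ of $x$. A stationary field $F$ is *$r$-local* if $|F|\le C$ and $|F(x;a)-F(x;a')|\le Ce^{-c\ell/r}$ for all such $a,a'$.

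Operators act on matrix fields column by column, and $I$ denotes the constant $n\times n$ identity matrix. We identify integral operators with their kernels.

**Lemma 2.2.** *The following hold uniformly in $r$.*

*(a) The sum and the product of two $r$-local operators are $r$-local. So are all $2r$-local operators, multiplication by $U$ or $U^*$, and $H_t$ and $S_t$ for $t\le2r$.*

*(b) An $r$-local operator extends to fields of polynomial growth, and it has norm $\lesssim1$ on $L^2$ and on $\mathcal H$.*

*(c) If $X$ is $r$-local, then $K=H_rXH_r$ satisfies*

$$|K(x,y)|\lesssim r^{-d}e^{-c|x-y|/r}.\tag{2.7}$$

*The fields $KI=H_rXI$ and $x\mapsto r^dK(x,x+z)$ are $r$-local, uniformly in $z$.*

*Proof.* We have

$$S_t=1-H_{2t}+2\int_0^{4t^2}\nabla\operatorname{div}e^{\tau\Delta}\,d\tau.$$

Away from the origin, the kernel $k_t$ of $S_t$ therefore obeys

$$|k_t(z)|\lesssim|z|^{-d}e^{-c|z|^2/t^2}.\tag{2.8}$$

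Together with $\|S_t\|\le1$, this gives the locality of $S_t$. For products, write $XY-X'Y'=(X-X')Y+X'(Y-Y')$, insert a partition into cubes of side $r$, and sum the exponentials. The other claims in (a) are immediate.

Part (b) follows from Minkowski's inequality and

$$\|XF\|_{L^2(\square_r(x))}\lesssim\sum_{k\in\mathbb Z^d}e^{-c|k|}\|F\|_{L^2(\square_r(x+rk))}.$$

For (c), the entries of $K(x,y)$ are $(Xg_r(\cdot-y)e,g_r(\cdot-x)e')_{L^2}$, and $\|g_r\|_{L^2(\square_r(rk))}\lesssim r^{-d/2}e^{-|k|}$. This gives (2.7) and $|K(x,y;a)-K(x,y;a')|\lesssim r^{-d}e^{-c\ell/r}$. Integrating the geometric mean of these two bounds in $y$ treats $KI$. ∎

For $H_t$ and $S_t$, the action on $\mathcal H$ in (b) agrees with the spectral one. Indeed, $S_tH_\tau$ has a Schwartz kernel, and we may let $\tau\to0$.

## 3. Optimal homogenization rates

Our main theorem requires no symmetry of $a$. Put $\mu_2(t):=(\log t)^{1/2}$, and $\mu_d(t):=1$ for $d\ge3$.

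**Theorem 3.1.** *Assume (2.2), (P1), and (P2), and let $\gamma>1/2$.*

*(i) The spaces $\mathcal C$ and $\mathcal A$ have dimension $n$. If $Z\in\mathcal C$ and $\langle Z\rangle=(\bar E,\bar J)$, then*

$$\|Z\|_{\mathcal H}\lesssim|(1-\Pi(\xi))\bar E|+|\Pi(\xi)\bar J|\qquad\text{for all }\xi\ne0.\tag{3.1}$$

*In particular, (2.4) has a unique solution.*

*(ii) For all $Z\in\mathcal C$, $x\in\mathbb R^d$, and real $t\ge1$,*

$$\big[\|Z\|_{L^2(\square_1(x))}\big]_\gamma\lesssim|\langle Z\rangle|,\qquad[H_tZ(x)-\langle Z\rangle]_\gamma\lesssim t^{-d/2}|\langle Z\rangle|.$$

*(iii) Choose $Z_j=(E_j,J_j)\in\mathcal C$ whose means form an orthonormal basis of $\mathcal A$. Write the solution of (2.4) as $(\nabla\bar u,\bar\jmath)=\sum_jc_j\langle Z_j\rangle$. For $f\in H^{d+1}(\mathbb R^d;\mathbb M)$ and $0<\varepsilon\le1/2$,*

$$\Big[\big\|\nabla u_\varepsilon-\textstyle\sum_jc_jE_j(\cdot/\varepsilon)\big\|_{L^2}\Big]_\gamma\lesssim\varepsilon\,\mu_d(1/\varepsilon)\,\|f\|_{H^{d+1}}.$$

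**Remark 3.2.** For bounded coefficients, (2.2) amounts to well-posedness. Suppose that, almost surely, (2.1) has a unique solution for every $f$. The norm of the solution operator is then finite and invariant under integer translations of $a$. By ergodicity it is deterministic, so (2.2) holds for some $\Lambda$.

**Remark 3.3.** The rates in (ii) and (iii) are optimal already for uniformly elliptic coefficients [3, 17]. The range $\gamma>1/2$ in (ii) is the one obtained there. For elliptic coefficients and $d\ge3$, the endpoint $\gamma=1/2$ is known for the two-scale error [17]; we do not claim it here. We also do not treat bounded domains, where boundary layers can have resonances of their own [6].

### 3.1. Stability of the damped and homogenized problems

Damping is not a small perturbation of $S$. It preserves stability for a different reason: a field on which a unitary operator and a contraction almost agree can lose almost no norm under the contraction.

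**Lemma 3.4.** *Let $W$ be $U$, $U^*$, or a constant unitary matrix with $\|(W-S)^{-1}\|\lesssim1$. Then $W-S_r$ is invertible and its inverse is $r$-local. Moreover, there is $s=s(d,m,\Lambda)>2$ with*

$$\|1_{\square_r(x)}(W-S_r)^{-1}1_{\square_r(y)}\|_{L^s\to L^s}\lesssim e^{-c|x-y|/r}.\tag{3.2}$$

*Proof.* Set $X:=W-S_r$ and $M:=H_{2r}$. Let $\|v\|_{L^2}=1$ and $\delta:=\|Xv\|_{L^2}$. Unitarity gives $\|(1-M)v\|_{L^2}\ge1-\delta$. Since $M^2+(1-M)^2\le1$, it follows that $\|Mv\|_{L^2}^2\le2\delta$. Hence

$$1\lesssim\|(W-S)v\|_{L^2}\le\delta+\sqrt{2\delta}.$$

The same argument applies to $X^*$, so $\|X^{-1}\|\lesssim1$.

We next use an argument of Meyers type [20]. The operator $N:=1-X^*X/4$ has norm at most $1-c$ on $L^2$. By the Calderón–Zygmund theorem, it has norm at most $C$ on $L^4$. Interpolation gives $s>2$ for which its $L^s$ norm is at most $1-c/2$. Thus $X^{-1}=\frac14\sum_{k\ge0}N^kX^*$ is bounded on $L^s$.

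The decay follows as in [8]. Let $\psi$ be bounded with $|\nabla\psi|\le\tau/r$, where $\tau\le1$. The operator $e^\psi S_re^{-\psi}-S_r$ has the kernel $(e^{\psi(x)-\psi(y)}-1)k_r(x-y)$. By (2.8) and Young's inequality, it has norm $\lesssim\tau$ on $L^2$ and on $L^s$. For small $\tau$, a Neumann series therefore bounds $e^\psi X^{-1}e^{-\psi}$ on both spaces. The choice $\psi=\tau\min\{|\cdot-y|,|x-y|\}/r$ proves (3.2) and its $L^2$ analogue.

The second locality bound now follows from

$$X(a)^{-1}-X(a')^{-1}=X(a)^{-1}\big(W(a')-W(a)\big)X(a')^{-1}.\qquad∎$$

We write $A_r:=(U-S_r)^{-1}$ and call $w_r:=A_rI$ the *damped corrector*. It satisfies $Uw_r=I+S_rw_r$.

**Lemma 3.5.** *The inverse $A_\infty:=(U-S_\infty)^{-1}$ exists on $\mathcal H$ and has norm $\lesssim1$. Let $w:=A_\infty I$. Then $B:=\langle w\rangle$ is unitary, and $\bar U:=B^{-1}$ satisfies*

$$|(\bar U-S(\xi))e|\gtrsim|e|\qquad\text{for all }e\in\mathbb M,\ \xi\ne0.\tag{3.3}$$

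*Proof.* By Lemmas 3.4 and 2.2(b), the operators $U-S_r$ and $U^*-S_r$ are uniformly bounded below on $\mathcal H$. Since $S_r\to S_\infty$ strongly, the same holds for $U-S_\infty$ and its adjoint. This proves the first claim. Taking norms in $Uwe=e+S_\infty we$ gives

$$\|we\|_{\mathcal H}^2=|e|^2+\|we\|_{\mathcal H}^2-|Be|^2,$$

so $B$ is unitary.

For $\zeta\in\mathbb R^d$, the operator $e^{-i\zeta\cdot x}A_re^{i\zeta\cdot x}$ is $r$-local with the same constants as $A_r$. It inverts $U-S_r^\zeta$, where $S_r^\zeta$ has the symbol $S_r(\cdot+\zeta)$. Consequently,

$$|e|\le\|we\|_{\mathcal H}\lesssim\|(U-S_r^\zeta)we\|_{\mathcal H}.$$

Take $\zeta=\tau\xi/r$ with $|\xi|=1$, and let $r\to\infty$. The symbol of $S_r^\zeta$ converges to that of $S$ away from the origin, and it equals $(1-e^{-4\tau^2})S(\xi)$ at the origin. Dominated convergence yields

$$|e|\lesssim|e-(1-e^{-4\tau^2})S(\xi)Be|.$$

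Let $\tau\to\infty$ and replace $e$ by $\bar Ue$. ∎

By (3.3) and Lemma 3.4, the multiplier $\bar A_r:=(\bar U-S_r)^{-1}$ is $r$-local.

## 4. Properties of the damped correctors

We measure the error at scale $r$ by the nonincreasing quantity

$$\eta_r:=\|H_r(w-B)\|_{\mathcal H}.$$

It controls the effect of the damping, and it is in turn controlled by the damped corrector.

**Lemma 4.1.** *We have $\|w-w_r\|_{\mathcal H}\lesssim\eta_{2r}$, and $\eta_\rho\lesssim\|H_\rho w_r^\circ\|_{\mathcal H}$ for $\rho\in\{r,2r\}$.*

*Proof.* The resolvent identity gives

$$w-w_r=A_rH_{2r}S_\infty w=A_\infty H_{2r}S_\infty w_r.\tag{4.1}$$

The first form proves the first claim. Insert the second into $\eta_\rho\le\|H_\rho w_r^\circ\|_{\mathcal H}+\|w-w_r\|_{\mathcal H}$ to obtain the other. ∎

The next lemma takes the place of a monotone energy. It shows that $\eta_r\to0$ uniformly in the law $\mathbb P$.

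**Lemma 4.2** (quasi-orthogonality). *For $N\ge2$,*

$$\sum_{k=0}^N\eta_{2^{k+1}}^2\lesssim\frac N{\log N}.$$

*Proof.* All scalar products and norms in this proof are those of $\mathcal H$. Put $v_k:=w_{2^k}$, $M_k:=H_{2^{k+1}}$, and $B_k:=\langle v_k\rangle$. Since $U$ is unitary and $S_{2^k}v_k$ has mean zero, the equation $Uv_k=I+S_{2^k}v_k$ implies

$$(v_k,v_j)=n+\big((1-M_k)v_k,(1-M_j)v_j\big).$$

Equivalently,

$$n=(M_kv_k,v_j)+\big((1-M_k)M_jv_k,v_j\big).\tag{4.2}$$

For $j=k$, this identity and Lemma 4.1 give

$$\omega_k:=n-|B_k|^2=\big((2M_k-M_k^2)v_k^\circ,v_k^\circ\big)\ge\|M_kv_k^\circ\|^2\gtrsim\eta_{2^{k+1}}^2.$$

Now let $j>k$. The symbol of $(1-M_k)M_j$ is at most $4^{k-j}$, so (4.2) gives $(M_kv_k,v_j)=n+O(2^{k-j})$. The field $M_jv_k$ is a Gaussian average, on a scale comparable to $2^j$, of the $2^k$-local field $H_{2^k}v_k$. Hence Corollary A.2 shows $\|M_jv_k-B_k\|\lesssim2^{k-j}$, and therefore $(M_jv_j,v_k)=(B_j,B_k)+O(2^{k-j})$. We conclude that

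$$\operatorname{Re}\big[(M_kv_k,v_j)-(M_jv_j,v_k)\big]\ge\tfrac12(\omega_j+\omega_k)-C2^{k-j}.$$

Divide by $j-k$ and sum over $0\le k<j\le N$. This yields

$$c\log N\sum_{k=0}^N\omega_k\le CN+\Big|\sum_{j\ne k}\frac{(M_kv_k,v_j)}{j-k}\Big|.$$

By Hilbert's inequality, the matrix with entries $1/(j-k)$ and zero diagonal has $\ell^2$ norm at most $\pi$. The last term is thus at most $\pi\sum_k\|v_k\|^2\lesssim N$. ∎

### 4.1. An algebraic rate

We define the T-matrix and its smoothed versions by

$$V:=\bar U-U,\qquad T_r:=V+VA_rV,\qquad K_r:=H_rT_rH_r,\qquad Y_r:=K_rI.$$

The operator $T_r$ is $r$-local. The field $T_rI$ is a damped analogue of the homogenization commutator of [11].

The identities $A_r-\bar A_r=A_rV\bar A_r=\bar A_rVA_r$ give

$$A_rV=\bar A_rT_r,\qquad VA_r=T_r\bar A_r.\tag{4.3}$$

Inserting these into $T_R-T_r=V(A_R-A_r)V$ and using the resolvent identity, we obtain the recursion

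$$T_R-T_r=T_r(\bar A_R-\bar A_r)T_R=T_R(\bar A_R-\bar A_r)T_r.\tag{4.4}$$

Since $(U-S_r)I=U$, we also have

$$A_rVI=(w_r-B)\bar U,\qquad T_rI=Vw_r\bar U,\qquad H_r(w_r-B)=(\bar A_rY_r)B.\tag{4.5}$$

**Lemma 4.3.** *We have*

$$\|H_rA_rVI\|_{\mathcal H}+\|H_rA_r^*V^*I\|_{\mathcal H}\lesssim\eta_r\lesssim\|Y_r\|_{\mathcal H},\qquad|\langle Y_r\rangle|\lesssim\eta_r^2.$$

*Proof.* The bounds $\|H_rA_rVI\|_{\mathcal H}\lesssim\eta_r\lesssim\|Y_r\|_{\mathcal H}$ follow from (4.5) and Lemma 4.1.

For the adjoint, $Uw=I+S_\infty w$ implies $(U^*-S_r)Uw=B+H_{2r}(w-B)$. Since $\bar U^*=B$, we get

$$A_r^*V^*I=A_r^*B-I=S_\infty w-A_r^*H_{2r}(w-B).$$

After applying $H_r$, both terms have norm $\lesssim\eta_r$.

Finally, $\langle Vw\rangle=\bar UB-I=0$, so $\langle Y_r\rangle=-\langle V(w-w_r)\rangle\bar U$. By (4.1), the entries of $\langle V(w-w_r)\rangle$ are

$$\big(H_r^3S_\infty we,\,H_rA_r^*V^*e'\big)_{\mathcal H}=O(\eta_r^2).\qquad∎$$

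At larger scales the error is therefore quadratic in $\eta_r$, up to terms that vanish as the scales separate.

**Lemma 4.4.** *For $r<R$, $p\ge1$, and $x,y\in\mathbb R^d$,*

$$R^d\|K_R(x,y)\|_{L^p(\Omega)}\lesssim\eta_r^2+r/R+\sqrt p\,(r/R)^{d/2}.\tag{4.6}$$

*Proof.* Let $\chi:=g_R(\cdot-y)$, and let $e,e'$ be unit vectors. We first show that every $r$-local operator $X$ satisfies

$$\|X(\chi e)-\chi Xe\|_{L^2}\lesssim rR^{-1-d/2}.\tag{4.7}$$

On the cube $\square_r(rk)$, we may replace $\chi$ by $\chi-\chi(rk)$. The norm on this cube is then at most

$$C\sum_{j\in\mathbb Z^d}e^{-c|j|}\,r^{d/2}\sup_{\square_r(rk+rj)}|\chi-\chi(rk)|.$$

Join the two cubes by a chain of $O(1+|j|)$ adjacent cubes, and use $\sum_kr^d\sup_{\square_r(rk)}|\nabla\chi|^2\lesssim R^{-2-d}$. The $\ell^2$ norm in $k$ of the $j$-th summand is then $\lesssim e^{-c|j|}(1+|j|)rR^{-1-d/2}$. This proves (4.7).

The entries of $K_R(x,y)$ are $(T_Ru,v)_{L^2}$ with $u:=\chi e$ and $v:=g_R(\cdot-x)e'$. Let $t=\sqrt{R^2-r^2}$ and $N:=S_R-S_r=H_r^4S_t$. The identity $A_R-A_r=A_r(N+NA_RN)A_r$ gives

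$$|((T_R-T_r)u,v)_{L^2}|\lesssim\|H_rA_rVu\|_{L^2}^2+\|H_rA_r^*V^*v\|_{L^2}^2.$$

By (4.7),

$$R^d\|H_rA_rVu\|_{L^2}^2\lesssim\int R^d\chi^2\,|H_rA_rVe|^2+(r/R)^2,$$

and the adjoint term is analogous. Since $v=H_r(g_t(\cdot-x)e')$, estimate (4.7) also gives

$$R^d(T_ru,v)_{L^2}=\int R^d\chi\,g_t(\cdot-x)\,(Y_re,e')+O(r/R).$$

Each of the three integrals has the form $\int\varphi F$. The weight $\varphi$ satisfies the hypothesis of Corollary A.2, the field $F$ is $r$-local, and $|\langle F\rangle|\lesssim\eta_r^2$ by Lemma 4.3. That corollary proves (4.6). ∎

**Lemma 4.5.** *With $\gamma_0:=1/(15d)$, we have*

$$\eta_R\lesssim R^{-1/15},\qquad[R^dK_R(x,y)]_{\gamma_0}\lesssim R^{-d\gamma_0}.$$

*Proof.* Interpolate (4.6) for $p=2$ with (2.7) and integrate in $y$. Together with Lemma 4.3, this gives

$$\eta_R\le C_1(\eta_r^2+r/R)^{3/4}\qquad\text{for }r<R.$$

Choose $\delta_0\le1/2$ such that $C_1(2\delta^2)^{3/4}\le\delta^{5/4}$ for all $\delta\le\delta_0$. Lemma 4.2 provides $r_0\lesssim1$ with $\eta_{r_0}\le\delta_0$.

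Set $\delta_{j+1}:=\delta_j^{5/4}$, and let $r_{j+1}$ be the smallest dyadic number above or equal to $r_j\delta_j^{-2}$. By induction, $\eta_{r_j}\le\delta_j$. Since $r_{j+1}\le r_j\delta_j^{-3}$, the sequence $r_j\delta_j^{12}$ does not increase. For $r_j\le R<r_{j+1}$, we therefore have

$$\eta_R^{15}\le\delta_{j+1}^{12}\le r_0/R.$$

This proves the first estimate.

For the second, put $L:=Rp^{-1/d}$. If $L\ge4$, choose $r\in(\sqrt L/2,\sqrt L]$ in (4.6). This gives

$$R^d\|K_R(x,y)\|_{L^p(\Omega)}\lesssim L^{-1/15}=p^{\gamma_0}R^{-d\gamma_0}.$$

If $L<4$, the same bound follows from (2.7). ∎

### 4.2. The central limit scaling

We say that a family $(X_r)$ of random kernels satisfying (2.7) has *order* $\gamma\ge0$ if

$$\sup_{x,y}\,[r^dX_r(x,y)]_\gamma\lesssim r^{-d\gamma+\kappa}\qquad\text{for every }\kappa>0.$$

Every family satisfying (2.7) has order $0$. Interpolation with (2.7) shows that order $\gamma$ implies every smaller order. It also shows that, for every $\kappa>0$ and all $\theta\le1$ sufficiently close to $1$,

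$$\int r^{-d}\Big(\sup_x\,[r^dX_r(x,x+z)]_\gamma\Big)^\theta dz\lesssim r^{-d\gamma+\kappa}.\tag{4.8}$$

By (4.8) and Hölder's inequality, orders add under composition.

Define $\tilde K_r:=H_rT_{2r}H_r$, and set $Q_1:=\tilde K_1$ and $Q_r:=\tilde K_r-K_r$ for $r\ge2$. Telescoping gives, for $R\ge2$,

$$K_R=\sum_{r<R}H_tQ_rH_t,\qquad Y_R=\sum_{r<R}H_tF_r,\tag{4.9}$$

where $F_r:=Q_rI$ and $t=\sqrt{R^2-r^2}\in[R/2,R]$.

From now on we assume $1/2<\gamma\le1/2+\gamma_0$. This is no restriction, because $[\,\cdot\,]_\gamma$ decreases in $\gamma$.

**Lemma 4.6.** *For deterministic $\varphi_r\in L^1\cap L^2$,*

$$\sum_r\Big[\int\varphi_r(F_r-\mathbb EF_r)\Big]_\gamma\lesssim\sup_r\|\varphi_r\|_{L^2}.\tag{4.10}$$

*Moreover, $[Y_R(x)]_\gamma\lesssim R^{-d/2}$ and $|\mathbb EY_R(x)|\lesssim R^{-d}$.*

*Proof.* *Step 1: the increments fluctuate less than $K$.* By (2.6),

$$\bar A_{2r}-\bar A_r=H_rD_rH_r\qquad\text{with }D_r:=H_r\bar A_{2r}S_{\sqrt3r}\bar A_rH_r.$$

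The kernel $D_r$ is deterministic and satisfies (2.7). Dropping the index $r$, the recursion (4.4) becomes

$$\tilde K=K+KD\tilde K=K+\tilde KDK.$$

By Lemma 4.5, $K$ has order $\gamma_0$, and hence so does $\tilde K$. Let primes denote an independent copy of $a$, and put $W:=K-K'$. The two forms of the recursion give

$$\tilde K-\tilde K'=(1+\tilde KD)W(1+D\tilde K').$$

For $r\ge2$, this means

$$Q-Q'=\tilde KDW+WD\tilde K'+\tilde KDWD\tilde K'.$$

By Jensen's inequality and the triangle inequality, $X-\mathbb EX$ and $X-X'$ have the same orders. Thus, if $K-\mathbb EK$ has order $\alpha$, then $Q-\mathbb EQ$ has order $\alpha+\gamma_0$.

*Step 2: averaging the increments.* Suppose that $K-\mathbb EK$ has order $\alpha$, and put $\beta:=\min\{\alpha+\gamma_0,1/2\}$. We have

$$(H_tQ_rH_t)(x,y)=\iint g_t(x-v)\,g_t(v+z-y)\,Q_r(v,v+z)\,dv\,dz.$$

For fixed $z$, the field $r^dQ_r(v,v+z)$ is $r$-local. The product of the two Gaussians has $L^{1/(1-\beta)}$ norm $\lesssim R^{-d-d\beta}$. Apply Lemma A.1 in $v$ and then (4.8) in $z$. By (4.9),

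$$[R^d(K_R-\mathbb EK_R)(x,y)]_\beta\lesssim\sum_{r<R}(r/R)^{d\beta}r^{-d\beta+\kappa}\lesssim R^{-d\beta+\kappa}.$$

So $K-\mathbb EK$ has order $\beta$. Starting from $\alpha=0$, we reach order $1/2$ after at most $8d$ repetitions. By Step 1, $Q-\mathbb EQ$ then has order $1/2+\gamma_0$.

*Step 3: conclusion.* By (4.8), $[F_r(x)-\mathbb EF_r(x)]_\gamma\lesssim r^{-d\gamma+\kappa}$. Lemma A.1, with $\theta$ close to $1$, bounds the $r$-th term of (4.10) by $Cr^{d/2-d\gamma+2\kappa}\|\varphi_r\|_{L^2}$. Since $\gamma>1/2$, these bounds are summable for small $\kappa$. This proves (4.10).

Together with (4.9), it gives $[Y_R(x)-\mathbb EY_R(x)]_\gamma\lesssim R^{-d/2}$. Lemma 4.3 and Corollary A.2 give $|\mathbb EY_R(x)|\lesssim\eta_R^2+e^{-R^2}$. Therefore

$$\eta_R\lesssim\|Y_R\|_{\mathcal H}\lesssim R^{-d/2}+\eta_R^2.$$

By Lemma 4.5, the last term can be absorbed for $R\ge C$. Hence $\eta_R\lesssim R^{-d/2}$, and both bounds on $Y_R$ follow. ∎

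We can now remove the damping. The exponent $s>2$ of Lemma 3.4 makes the sum over large scales converge.

**Lemma 4.7.** *For $x\in\mathbb R^d$ and real $t\ge1$,*

$$\big[\|w\|_{L^2(\square_1(x))}\big]_\gamma\lesssim1,\qquad[H_t(w-B)(x)]_\gamma+[H_t(Uw-I)(x)]_\gamma\lesssim t^{-d/2}.$$

*Proof.* Let $X$ be one of $1$, $S_r$, $S_{\sqrt3r}$. By (4.5),

$$XH_{2r}(w_r-B)=(XH_r^3\bar A_rY_r)B.$$

The multiplier $XH_r^3\bar A_r$ satisfies (2.7). Lemma 4.6 therefore gives

$$[XH_{2r}(w_r-B)(x)]_\gamma\lesssim r^{-d/2}.\tag{4.11}$$

By (2.6), $w_{2r}-w_r=A_{2r}S_{\sqrt3r}H_{2r}(w_r-B)$. Using (3.2), (4.11), and Minkowski's inequality for moments $p\ge s$, we obtain

$$\big[\|w_{2r}-w_r\|_{L^s(\square_r(x))}\big]_\gamma\lesssim r^{d/s-d/2}.$$

Since $s>2$ and $w_r\to w$ in $\mathcal H$, summation over $r\ge R$ gives

$$\big[R^{-d/s}\|w-w_R\|_{L^s(\square_R(x))}\big]_\gamma\lesssim R^{-d/2}.\tag{4.12}$$

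For $R=1$, this proves the first claim, because $\|w_1\|_{L^2(\square_1(x))}\lesssim1$.

Next write

$$w-B=(w-w_R)+(w_R-B),\qquad Uw-I=U(w-w_R)+S_R(w_R-B),$$

and apply $H_{2R}$. The first terms are bounded by (4.12) and Hölder's inequality on each cube, and the second terms by (4.11). This proves the second claim for $t=2R$. The semigroup property extends it to all $t\ge2$. For $1\le t\le2$, it follows from the first claim. ∎

By Lemma 2.1, the elements $Z=(E,J)$ of $\mathcal C$ are exactly those given by

$$J+iE=we,\qquad J-iE=Uwe,\qquad e\in\mathbb M.\tag{4.13}$$

Here $e=\langle J\rangle-i\langle E\rangle$, so Lemma 4.7 is Theorem 3.1(ii) for Hermitian $a$. The error estimate also needs a bound on potentials.

**Lemma 4.8.** *Let $Z\in\mathcal C$ with $|\langle Z\rangle|\le1$, let $R\ge2$, and set $\Phi_R:=\int_0^{8R^2}e^{\tau\Delta}Z^\circ\,d\tau$. Then*

$$\big[\|\nabla\Phi_R\|_{L^2(\square_1(x))}\big]_\gamma\lesssim\mu_d(R).$$

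*Proof.* The kernel of $\nabla e^{\tau\Delta}$ has $L^1$ norm $\lesssim\tau^{-1/2}$. By Lemma 4.7, the integral over $\tau\le2$ contributes $O(1)$. For $\tau\ge2$, the same lemma gives $[\nabla e^{\tau\Delta}Z^\circ(x)]_\gamma\lesssim\tau^{-1/2-d/4}$. This is integrable if $d\ge3$.

Let $d=2$, and put $\Xi:=Vw\bar U$. Then $\Xi B=(\bar U-S_\infty)(w-B)$ and $Uw-I=S_\infty(w-B)$. By (3.3) and (4.13), $Z^\circ$ is the image of $\Xi$ under a multiplier $\mathfrak m(\xi)$ that is homogeneous of degree zero. Its derivatives of each order are uniformly bounded on the unit sphere.

The remaining part of $\nabla\Phi_R$ is $\sum_{\rho\le R}G_\rho H_\rho\Xi$, where $G_\rho$ has the symbol

$$\int_{2\rho^2}^{8\rho^2}i\xi\otimes\mathfrak m(\xi)\,e^{-(\tau-\rho^2)|\xi|^2}\,d\tau.$$

The symbol of $G_1$ decays rapidly, and its derivatives of order $k$ are $O(|\xi|^{1-k})$ near the origin. A dyadic decomposition in $\xi$ shows that its kernel is integrable. By scaling, the kernel of $G_\rho$ has $L^1$ norm $\lesssim\rho$.

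From (4.1), (4.3), and (4.5), we obtain

$$H_\rho\Xi-Y_\rho=K_\rho\,(H_\rho\bar A_\rho H_\rho)\,H_\rho(Uw-I)\,\bar U.$$

Write $\gamma=1/2+2\delta$. The family $K$ has order $\delta$, and Lemma 4.7 holds with the exponent $1/2+\delta$. Hölder's inequality gives

$$[(H_\rho\Xi-Y_\rho)(x)]_\gamma\lesssim\rho^{-1-\delta}.$$

Also $|\mathbb EY_\rho|\lesssim\rho^{-2}$. Up to a total error $O(1)$, we may thus omit $\rho=1$ and replace $H_\rho\Xi$ by $Y_\rho-\mathbb EY_\rho$. By (4.9),

$$\sum_{2\le\rho\le R}G_\rho(Y_\rho-\mathbb EY_\rho)=\sum_{r<R}\varphi_r*(F_r-\mathbb EF_r),\qquad\hat\varphi_r(\xi)=\int_{8r^2}^{8R^2}i\xi\otimes\mathfrak m(\xi)\,e^{-(\tau-r^2)|\xi|^2}d\tau.$$

Plancherel's theorem yields

$$\|\varphi_r\|_{L^2}^2\lesssim\int|\xi|^2\Big(\int_1^{8R^2}e^{-\tau|\xi|^2}d\tau\Big)^2d\xi\le\int_1^{8R^2}\!\!\int e^{-\tau|\xi|^2}\,d\xi\,d\tau\lesssim\log R.$$

The claim now follows from (4.10). ∎

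### 4.3. Proof of the main result

*Proof of Theorem 3.1.* *Parts (i) and (ii).* First let $a$ be Hermitian. By (4.13), $\dim\mathcal C=n$ and $\|Z\|_{\mathcal H}\lesssim|e|$. The computation (2.5) gives

$$(\bar U-S(\xi))Be=2\big(\Pi(\xi)\bar J-i(1-\Pi(\xi))\bar E\big).$$

Thus (3.3) proves (3.1). Part (ii) is Lemma 4.7.

For general $a$, the corrector space of $\tilde a$ is the direct sum of those of $a$ and $a^*$. Therefore (3.1), part (ii), and Lemma 4.8 hold for both $a$ and $a^*$. By (3.1), the map

$$Z\mapsto(1-\Pi(\xi))\bar E+\Pi(\xi)\bar J\in\mathbb M$$

is injective, so both corrector spaces have dimension at most $n$. Their dimensions add up to $2n$, so both equal $n$. The map is then bijective, with an inverse bounded uniformly in $\xi$. The Fourier transform now solves (2.4) uniquely and gives $\|c_j\|_{H^{d+1}}\lesssim\|f\|_{H^{d+1}}$.

*Part (iii).* Let $\mathcal E:=\nabla u_\varepsilon-\sum_jc_jE_j(\cdot/\varepsilon)$. Equations (2.1) and (2.4) imply

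$$(1-\Pi)\mathcal E=-(1-\Pi)\sum_jc_jE_j^\circ(\cdot/\varepsilon),\qquad\Pi a(\cdot/\varepsilon)\mathcal E=-\Pi\sum_jc_jJ_j^\circ(\cdot/\varepsilon).$$

Choose $R\in[1/\varepsilon,2/\varepsilon)$. For fixed $j$, let $\Phi_R=(\Phi^E,\Phi^J)$ be the potential of $Z_j$ from Lemma 4.8. Then

$$Z_j^\circ=e^{8R^2\Delta}Z_j^\circ-\Delta\Phi_R.$$

Since $\Phi^E$ is curl free, $\Delta\Phi^E=\nabla\phi$ with $\phi:=\operatorname{div}\Phi^E$. Since $\Phi^J$ is divergence free, $\Delta\Phi^J=\operatorname{div}\sigma$ row by row, with the skew tensor $\sigma_{kl}:=\partial_l\Phi^J_k-\partial_k\Phi^J_l$.

The projection $1-\Pi$ annihilates $\nabla(c_j\phi(\cdot/\varepsilon))$, and $\Pi$ annihilates $\operatorname{div}(c_j\sigma(\cdot/\varepsilon))$. The product rule and (2.3) therefore give

$$\|\mathcal E\|_{L^2}\lesssim\sum_j\big\|(|c_j|+|\nabla c_j|)\,\Theta_j(\cdot/\varepsilon)\big\|_{L^2},\qquad\Theta_j:=|e^{8R^2\Delta}Z_j^\circ|+\varepsilon|\nabla\Phi_R|.$$

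The square of the $j$-th norm is at most $\sum_{k\in\mathbb Z^d}b_k\|\Theta_j\|_{L^2(\square_1(k))}^2$, where

$$b_k:=\varepsilon^d\sup_{\varepsilon\square_1(k)}(|c_j|+|\nabla c_j|)^2.$$

Sobolev's inequality on each cube gives $\sum_kb_k\lesssim\|f\|_{H^{d+1}}^2$. This also shows that all products used above lie in $L^2$ almost surely. Finally, part (ii) and Lemma 4.8 give

$$\big[\|\Theta_j\|_{L^2(\square_1(k))}\big]_\gamma\lesssim\varepsilon\mu_d(1/\varepsilon).$$

Minkowski's inequality in $L^{p/2}(\Omega)$, $p\ge2$, completes the proof. ∎

## 5. Homogenized matrices

In the standard situations, (2.4) is an equation with a constant coefficient.

**Corollary 5.1.** *In addition to the assumptions of Theorem 3.1, suppose that one of the following holds:*

*(a) $a$ is real and $m<d$;*

*(b) $2m<d$;*

*(c) almost surely, $\operatorname{Re}(a\nabla u,\nabla u)_{L^2}\ge\Lambda^{-1}\|\nabla u\|_{L^2}^2$ whenever $\nabla u\in L^2$.*

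*Then $\mathcal A$ is the graph of some $\bar a\in\mathcal L(\mathbb M)$ with $|\bar a|\lesssim1$, and $|(\bar a(b\otimes\xi))\xi|\gtrsim|b||\xi|^2$ for all $b\in\mathbb C^m$ and $\xi\in\mathbb R^d$.*

*Proof.* Since $\dim\mathcal A=n$, it suffices to show $|\bar J|\lesssim|\bar E|$ on $\mathcal A$. The lower bound is then (3.1) with $\bar E=b\otimes\xi$.

In case (b), there is a real $\xi\ne0$ with $\bar J\xi=0$, and (3.1) gives the claim. In case (a), $\mathcal A$ is invariant under conjugation, and the same argument applies to its real elements.

In case (c), coercivity extends to fields $\nabla\phi$ with $\phi,\nabla\phi\in\mathcal H$, by cutting off $\phi$ on large cubes. By the proof above, $E^\circ$ is a limit of such fields. Since $(J,E^\circ)_{\mathcal H}=0$,

$$\Lambda^{-1}\|E^\circ\|_{\mathcal H}^2\le\operatorname{Re}(aE^\circ,E^\circ)_{\mathcal H}=-\operatorname{Re}(a\bar E,E^\circ)_{\mathcal H}.$$

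Hence $|\bar J|\le\Lambda\|E\|_{\mathcal H}\lesssim|\bar E|$. ∎

Case (a) includes all real scalar equations. Condition (c), together with $|a|\le\Lambda$, already implies (2.2). So the optimal finite-range estimates hold under the integrated coercivity of [14, 15], without a functional inequality.

## 6. Examples

### 6.1. Two-phase media with negative contrast

Let $m=1$, and let $D$ be a random set whose indicator satisfies (P1) and (P2). Let $a=1$ outside $D$ and $a=z\ne1$ in $D$. On gradients,

$$\Pi a\Pi=1+(z-1)\Pi1_D\Pi.$$

By ergodicity, the self-adjoint operator $\Pi1_D\Pi$ on gradients has a deterministic spectrum $\Sigma\subseteq[0,1]$. Theorem 3.1 applies whenever $1/(1-z)\notin\Sigma$, including in all gaps of $\Sigma$. For every other $z$, problem (2.1) is almost surely ill posed.

For a concrete range, let $D$ be a union of balls that remain disjoint after concentric enlargement by a factor $1/\tau>1$. Let $z=-\lambda<0$. We verify (2.2) by T-coercivity [5, 7]. Given $u$, put

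$$X:=\|\nabla u\|_{L^2(\mathbb R^d\setminus D)},\qquad Y:=\|\nabla u\|_{L^2(D)}.$$

Harmonic extension into each ball, or into each surrounding shell, gives $\lambda_*=\lambda_*(d,\tau)$ and two functions:

- $u_1$ equals $u$ outside $D$ and satisfies $\|\nabla u_1\|_{L^2(D)}^2\le\lambda_*X^2$.
- $u_2$ vanishes outside the enlarged balls, has $\nabla u_2=\nabla u$ in $D$, and satisfies $\|\nabla u_2\|_{L^2(\mathbb R^d\setminus D)}^2\le\lambda_*Y^2$.

For $v=2u_1-u$ and $v=u-2u_2$, the real part of $(a\nabla u,\nabla v)_{L^2}$ is at least

$$X^2+\lambda Y^2-2\lambda\sqrt{\lambda_*}\,XY\qquad\text{and}\qquad X^2+\lambda Y^2-2\sqrt{\lambda_*}\,XY,$$

respectively. Thus (2.2) holds if $\lambda<1/\lambda_*$ or $\lambda>\lambda_*$.

For $d=2$, Fourier series give $\lambda_*=(1+\tau^2)/(1-\tau^2)$. Every negative contrast other than $-1$ is therefore covered once the discs are sufficiently separated. These are hard-core ensembles of the kind proposed in [9].

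### 6.2. A system with a constrained limit

Corollary 5.1 does not extend to all systems. We use a variant of Hill's exactly solvable composite [18]. Let $m=d$, let $\beta=\pm1$ be independent fair signs on the unit cubes, and set

$$aE:=E+(\beta-1)(\operatorname{tr}E)\,\mathrm{Id}.$$

If $u_s$ and $v_s$ denote the solenoidal parts of $u$ and $v$, then

$$(a\nabla u,\nabla v)_{L^2}=(\nabla u_s,\nabla v_s)_{L^2}+(\beta\operatorname{div}u,\operatorname{div}v)_{L^2}.$$

Choosing $v_s=u_s$ and $\operatorname{div}v=\beta\operatorname{div}u$ verifies (2.2).

Every constant trace-free $E$ gives $(E,E)\in\mathcal C$. The stationary field $E=\nabla^2\Delta^{-1}\beta$ has mean zero, and its flux $J=E+(1-\beta)\mathrm{Id}$ is divergence free with mean $\mathrm{Id}$. Since $\dim\mathcal A=d^2$, we conclude that

$$\mathcal A=\{(\bar E,\bar E-q\,\mathrm{Id}):\ \operatorname{tr}\bar E=0,\ q\in\mathbb C\}.$$

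The homogenized problem is the Stokes system

$$-\Delta\bar u+\nabla q=\operatorname{div}f,\qquad\operatorname{div}\bar u=0,$$

and Theorem 3.1 gives convergence to it at the stated rates.

## Appendix A. Averages of local fields

Independence enters the estimates only through the following lemma. Related statements appear in [3, 17].

**Lemma A.1.** *Let $F$ be an $r$-local field and $\gamma,\theta\in(0,1)$. Put $\beta:=\min\{\gamma,1/2\}$ and $\sigma:=\sup_x[F(x)-\mathbb EF(x)]_\gamma$. For deterministic $\varphi\in L^1\cap L^2$,*

$$\Big[\int\varphi\,(F-\mathbb EF)\Big]_\gamma\lesssim\sigma^\theta r^{d\beta}\|\varphi\|_{L^{1/(1-\beta)}}.$$

*Proof.* Put $q:=1/(1-\beta)$. We first recall that independent centered variables $X_i$ with $[X_i]_\gamma\le b_i$ satisfy

$$\Big[\sum_iX_i\Big]_\gamma\lesssim b:=\Big(\sum_ib_i^q\Big)^{1/q}.\tag{A.1}$$

We may assume that they are real. Expanding the exponential bounds $\log\mathbb Ee^{tX_i}$ by $C|tb_i|^2$ if $|tb_i|\le1$, and by $C|tb_i|^{1/(1-\gamma)}$ otherwise. Both exponents are at least $q$, so

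$$\log\mathbb Ee^{t\sum_iX_i}\lesssim1+|tb|^{1/(1-\gamma)}.$$

Chernoff's inequality proves (A.1).

For $j\ge1$, let $F^j(x)$ be the conditional expectation of $F(x)$ given the coefficients within distance $jr$ of $\lfloor x\rfloor\in\mathbb Z^d$. Let $F^0:=\mathbb EF$. Integrating the locality bound against the conditional law gives $|F-F^j|\lesssim e^{-cj}$. Hence

$$F-\mathbb EF=\sum_{j\ge1}G^j,\qquad G^j:=F^j-F^{j-1}.$$

The fields $G^j$ are centered and satisfy

$$[G^j(x)]_\gamma\lesssim\min\{\sigma,e^{-cj}\}\le\sigma^\theta e^{-c(1-\theta)j}.$$

Partition $\mathbb R^d$ into lattice cubes $P$ of side $3jr$, and split these into $2^d$ parity classes. By (P2), the variables $\int_P\varphi G^j$ within one class are independent. Moreover,

$$\int_P|\varphi|\le(3jr)^{d\beta}\|\varphi\|_{L^q(P)}.$$

Thus (A.1) gives

$$\Big[\int\varphi G^j\Big]_\gamma\lesssim\sigma^\theta e^{-c(1-\theta)j}(jr)^{d\beta}\|\varphi\|_{L^q}.$$

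Summation over $j$ proves the lemma. ∎

**Corollary A.2.** *Let $F$ be an $r$-local field. Then $|H_R\mathbb EF-\langle F\rangle|\lesssim e^{-R^2}$. If*

$$\|\varphi\|_{L^1}+R\|\nabla\varphi\|_{L^1}+R^{d/2}\|\varphi\|_{L^2}\lesssim1,$$

*then, for $p\ge1$,*

$$\Big\|\int\varphi F^\circ\Big\|_{L^p(\Omega)}\lesssim R^{-1}+\sqrt p\,(r/R)^{d/2}.$$

*The first estimate also holds for any $F\in\mathcal H$ with $\|F\|_{\mathcal H}\lesssim1$, in particular for $F=T_RI$.*

*Proof.* The function $\mathbb EF$ is $\mathbb Z^d$-periodic with mean $\langle F\rangle$, and its Fourier coefficients are bounded by $\|F\|_{\mathcal H}$. This gives the first estimate. Poincaré's inequality on unit cubes gives

$$\Big|\int\varphi\,(\mathbb EF-\langle F\rangle)\Big|\lesssim\|\nabla\varphi\|_{L^1}.$$

Combine this with Lemma A.1 for $\gamma=1/2$. ∎
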